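\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\er}{\mathbb R}
\newcommand{\cee}{\mathbb C}
\newcommand{\tee}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\CUE}{\mathrm{CUE}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\B}{\mathfrak B}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Macroscopic universality and extreme values of\\ characteristic polynomials in the two-matrix model}
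\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider pairs of $n\times n$ Hermitian matrices with density proportional to
\[
\exp\left(-n\Tr\left(V(M_1)+W(M_2)-\tau M_1M_2\right)\right),
\]
for general polynomial potentials and any nonzero coupling. We prove that, after a deterministic analytic change of variable, the bulk eigenvalues of $M_1$ and $M_2$ are jointly contiguous to the eigenangles of two independent Haar unitary matrices. This holds on intervals of macroscopic length. On windows containing $o(n)$ eigenvalues, the total variation distance to two independent sine processes tends to zero. As an application, the maximum of the centered logarithm of the characteristic polynomial over any bulk interval is $\log n-\frac34\log\log n$ up to a tight error, and the same holds for $\pi$ times the centered counting function. We make no assumption of convexity, symmetry, weak coupling or off-criticality, and the number of cuts is arbitrary.
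\end{abstract}

\section{Introduction and statement of results}

\subsection{The two-matrix model}

Let $M=(M_1,M_2)$ be a pair of $n\times n$ Hermitian matrices with law
\begin{equation}\label{model}
\frac1{Z_n}\exp\left(-n\Tr\left(V(M_1)+W(M_2)-\tau M_1M_2\right)\right)dM_1\,dM_2 .
\end{equation}
Here $V$ and $W$ are real polynomials of even degree with positive leading coefficients, not both quadratic, and $\tau\neq0$. Replacing $M_2$ by $-M_2$ if necessary, we take $\tau>0$. These are our only assumptions.

For finite $n$ the model is well understood. Its eigenvalues form a determinantal process \cite{EM}, described by biorthogonal polynomials \cite{EMcL} which solve a Riemann-Hilbert problem \cite{KMcL}. Delvaux \cite{Del} expressed averages of products and ratios of the two characteristic polynomials as determinants built from these objects. The simplest case says that the monic biorthogonal polynomial of degree $N$ is
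\begin{equation}\label{heine}
p_N(x)=\E\det(x-M_1),
\end{equation}
where the matrices have size $N$ and the exponent in \eqref{model} is kept unchanged.

One wants such formulas mainly in order to understand eigenvalues and characteristic polynomials for large $n$. The Riemann-Hilbert analysis has been carried out for even $V$ and even quartic $W$, in \cite{DK,Mo,DKM}. Figalli and Guionnet \cite{FG} proved universality for weakly coupled matrices. In this paper we treat the general case, and we compare the joint law of a positive fraction of all eigenvalues with a single reference model.

\subsection{Unfolding and reference processes}

We write $L_A$ for the empirical spectral measure of a matrix $A$, and $N_j(x)$ for the number of eigenvalues of $M_j$ in $(-\infty,x]$. Guionnet \cite[Theorem 1.1]{Gui} proved that $L_{M_j}$ converges to a deterministic measure $\mu_j$ when both potentials have degree at least four. If one potential is quadratic, convergence follows from the one-matrix case by a Gaussian integration. We will see that $\mu_j$ has a continuous density $\rho_j$. The \emph{bulk} of $M_j$ is the open set $\{\rho_j>0\}$, and $F_j$ denotes the distribution function of $\mu_j$.

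By an \emph{unfolding} for $M_j$ we mean a sequence of deterministic distribution functions $F_{j,n}$ with the following properties on each compact subset of the bulk. They are real analytic for large $n$, they converge to $F_j$ with all derivatives, and
\begin{equation}\label{meancount}
nF_{j,n}(x)=\E N_j(x)+O(1).
\end{equation}
For a subset $A$ of the bulk, the unfolded eigenvalues are
\[
\Xi_j(A)=\{F_{j,n}(\lam):\ \lam\in A\text{ is an eigenvalue of }M_j\}.
\]

We use two reference processes. The first, $\CUE_n$, consists of the points $\theta_1,\dots,\theta_n\in\tee=[0,1)$ such that the $e^{2\pi i\theta_k}$ are the eigenvalues of a Haar unitary matrix. The second, $\Sine_n$, is the sine process of density $n$. They are determinantal with the respective kernels
\[
\frac{\sin\pi n(s-s')}{\sin\pi(s-s')},\qquad\qquad \frac{\sin\pi n(s-s')}{\pi(s-s')}.
\]
We put $\TV(P,Q)=\sup_E|P(E)-Q(E)|$, and $O_{\Prob}(1)$ denotes a tight sequence of random variables.

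\subsection{Main results}

\begin{theorem}\label{thm:contig} (Contiguity to the CUE:)
There are unfoldings $F_{1,n},F_{2,n}$ with the following property. For $j=1,2$, let $I_j$ be a compact subset of the bulk of $M_j$. Let $\Theta_1,\Theta_2$ be independent copies of $\CUE_n$, restricted to $F_{1,n}(I_1)$ and $F_{2,n}(I_2)$ respectively. Then for every sequence of measurable sets $E_n$ of pairs of configurations,
\[
\Prob\big((\Theta_1,\Theta_2)\in E_n\big)\to0\quad\Longrightarrow\quad
\Prob\big((\Xi_1(I_1),\Xi_2(I_2))\in E_n\big)\to0 .
\]
\end{theorem}

Thus any property that the CUE has with high probability on these arcs passes to the two-matrix model, whatever its scale and however many eigenvalues it involves. On slightly smaller windows the probabilities themselves agree.

\begin{theorem}\label{thm:tv} (Universality in total variation:)
With the same unfoldings and sets $I_j$, there is a constant $C$ such that for all large $n$ and all Borel sets $A_j\subset I_j$,
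\[
\TV\Big(\big(\Xi_1(A_1),\Xi_2(A_2)\big),\ \Sine_n|_{F_{1,n}(A_1)}\otimes\Sine_n|_{F_{2,n}(A_2)}\Big)
\le C\big(|A_1|+|A_2|\big)^{2/3}+Cn^{-3/2}.
\]
\end{theorem}

Theorems~\ref{thm:contig} and \ref{thm:tv} are proved in Section~\ref{sec:main}. The usual sine process limit corresponds to $|A_j|=O(1/n)$; see Section~\ref{sec:sine}. The closest macroscopic comparisons that we know of are the changes of variables and transport maps of \cite{Shch,BFG,FG}. They require a regular equilibrium measure and, for several matrices, a small coupling. For the distance between eigenvalue counts of the CUE and the sine process, see \cite{MM}.

Next we turn to characteristic polynomials. Put $m_n=\log n-\frac34\log\log n$.

\begin{theorem}\label{thm:max} (Extreme values:)
Let $I$ be a compact interval of positive length in the bulk of $M_j$. Let $X_n(x)$ be one of $\log|\det(x-M_j)|$, $\pi N_j(x)$ and $-\pi N_j(x)$. Then
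\begin{equation}\label{FHK}
\sup_{x\in I}\big(X_n(x)-\E X_n(x)\big)=m_n+O_{\Prob}(1).
\end{equation}
For $X_n(x)=\log|\det(x-M_j)|$ and $0<\gamma<2$ we also have
\begin{equation}\label{chaos}
\log\int_I e^{\gamma(X_n(x)-\E X_n(x))}\,dx=\frac{\gamma^2}4\log n+O_{\Prob}(1).
\end{equation}
\end{theorem}

Theorem~\ref{thm:max} is proved in Section~\ref{sec:extreme}. Formula \eqref{FHK} is the prediction of Fyodorov, Hiary and Keating \cite{FHK}, up to tightness. For the CUE it is due to Chhaibi, Madaule and Najnudel \cite{CMN}, whose theorem we use; the limit law was obtained in \cite{PZ}. The Hermitian version was conjectured for the GUE in \cite{FS}. Its leading order for one-cut one-matrix models was proved in \cite{LP,BLZ}, and the second order for Gaussian $\beta$-ensembles in \cite{AZ}. With $W$ quadratic, Theorem~\ref{thm:max} covers every Hermitian one-matrix model with a polynomial potential of even degree at least four.

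The proofs have three parts. First we write $M=Y+\sqrt t\,G$, up to a small error, with $G$ an independent pair of GUE matrices and $t>0$ fixed. This is a version of the reverse heat flow of \cite{EPRSY}; for the planar flow equation see also \cite{BGI}. Given $Y$, the correlation kernel is explicit \cite{BH,Joh}.

The second part removes the dependence on $Y$. The conditional density of eigenvalues is random, and we need to know it to relative precision $1/n$ in a smooth norm. Concentration for $M$ does not give this by itself, since it would have to be continued analytically across the spectrum. We obtain the continuation from Eynard's master loop equation \cite{Ey}, which we show to hold for $Y$ beyond the physical sheet.

The third part passes from kernels to laws. Our kernels are not Hermitian, and on macroscopic intervals they do not approach the CUE kernel in trace norm. We represent the perturbation by fermionic operators acting on the CUE state, and then move these operators out of the interval by the argument of Reeh and Schlieder \cite{RS}.

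\subsection{Organization of this paper}

Section~\ref{sec:proofs} is devoted to Theorems~\ref{thm:contig} and \ref{thm:tv}. Section~\ref{sec:appl} contains the applications to local statistics and to extreme values. Section~\ref{sec:concl} discusses other models and some open questions.

\section{Proofs}\label{sec:proofs}

Section~\ref{sec:apriori} gives two a priori estimates. We construct $Y$ in Section~\ref{sec:flow} and the unfolding in Section~\ref{sec:loop}. The conditional kernel is computed in Section~\ref{sec:kernel}, and the comparison of laws is made in Section~\ref{sec:fock}.

We write $\tr=n^{-1}\Tr$, $\|M\|=\max_j\|M_j\|$ and $\B(r)=\{\|M\|\le r\}$. Statements proved for $M_1$ hold for $M_2$ by symmetry. The letter $I$ denotes a finite union of compact intervals of positive length in the bulk.

\subsection{A priori estimates}\label{sec:apriori}

\begin{lemma}\label{lem:conf} (Confinement:)
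There are $c,r_0>0$ such that, for matrices of size $n$ or $n+1$ with the exponent in \eqref{model},
\[
\Prob(\|M\|>r)\le e^{-cnr^2},\qquad r\ge r_0 .
\]
Moreover, the one-point function of the eigenvalues of $M_j$ is $O(n^4)$ on compact sets.
\end{lemma}

\begin{proof}
Let $N$ be the size, and label the eigenvalues of $M_1$ at random. Given $M_2$ and $x_2,\dots,x_N$, the remaining eigenvalue has density proportional to
\[
\prod_{i\ge2}(\xi-x_i)^2\,e^{-nV(\xi)}h(\xi),\qquad
h(\xi)=\int_{U(N)}e^{n\tau\Tr U\operatorname{diag}(\xi,x_2,\dots,x_N)U^*M_2}\,dU .
\]
Note that $|(\log h)'|\le n\tau\|M_2\|$. As $V$ and $W$ are not both quadratic, there is $b>0$ such that $V(\xi)-\tau b\xi^2$ and $W(\xi)-\tau\xi^2/b$ both exceed a positive multiple of $\xi^2$ at infinity.

A monic polynomial of degree $N-1$ has squared $L^2[-1,1]$ norm at least $4^{-N}$. So at points with $|\xi|\ge\max(1,|x_2|,\dots,|x_N|)$ and $b|\xi|\ge\|M_2\|$, the normalized density is at most
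\[
C^n|\xi|^{2N}\exp\big(-nV(\xi)+n\tau b|\xi|(|\xi|+1)\big).
\]
Integration gives the tail bound on the event $\|M_2\|\le b\|M_1\|$. On the complementary event we exchange the roles of the matrices.

On a compact set, $e^{-nV}h$ varies by a bounded factor over intervals of length $1/(n(1+\|M_2\|))$. By Nikolskii's inequality, the supremum of a nonnegative polynomial of degree at most $2n$ on an interval is at most $Cn^2$ times its mean. Hence the conditional density is at most $Cn^3(1+\|M_2\|)$, which gives the last claim.
\end{proof}

\begin{lemma}\label{lem:var} (Variance bound:)
For Lipschitz $f$ we have $\Var\Tr f(M_j)\le C\|f'\|_\infty^2$.
\end{lemma}

\begin{proof}
Put $w_k(x)=\int y^ke^{-n(V(x)+W(y)-\tau xy)}\,dy$. The kernel $e^{n\tau xy}$ is strictly totally positive. By the Andr\'eief identity, it follows that
\begin{equation}\label{cheb}
\det\big(w_{k-1}(x_i)\big)_{i,k=1}^m>0\qquad\text{for all $m$ and all }x_1<\dots<x_m .
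\end{equation}
The ordered eigenvalues of $M_1$ have density proportional to $\prod_{i<k}(x_k-x_i)\,D(x)$, where $D$ is the determinant \eqref{cheb} with $m=n$ \cite{EM}.

Fix $i<k$ and write $[a,b]$ for $D$ with $x_i=a$ and $x_k=b$. Let $a'=x_i+\epsilon$ and $b'=x_k+\epsilon$, with $\epsilon>0$ small. The Pl\"ucker relation reads
\[
[x_i,x_k]\,[a',b']-[x_i,b']\,[a',x_k]=[x_i,a']\,[x_k,b'] .
\]
By \eqref{cheb}, both factors on the right have sign $(-1)^{k-i-1}$. Hence $\partial_i\partial_k\log D\ge0$, and the same is true of the Vandermonde factor.

The chamber $x_1<\dots<x_n$ is a convex sublattice, so the density is log-supermodular. By the FKG inequality \cite{KR}, increasing functions are positively correlated. As in \cite{New}, we apply this to the two functions $\sum_i(\|f'\|_\infty x_i\pm f(x_i))$ for real $f$. This gives
\[
\Var\Tr f(M_1)\le\|f'\|_\infty^2\Var\Tr M_1 .
\]

It remains to bound the last variance. Write $xp_i=\sum_{k\le i+1}J_{ik}p_k$, so that $J_{i,i+1}=1$. The correlation kernel of $M_1$ is the biorthogonal projection onto the span of $p_0,\dots,p_{n-1}$. Therefore
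\[
\Var\Tr M_1=\sum_{i<n\le k}J_{ik}J_{ki}=J_{n,n-1}.
\]

We use the interlacing of zeros, see \cite{DGK}. A nonzero real combination of $p_n$ and $p_{n+1}$ is orthogonal to $w_0,\dots,w_{n-1}$. By \eqref{cheb} it changes sign at least $n$ times, so its zeros are real and simple. Thus the Wronskian of $p_n$ and $p_{n+1}$ has no real zero, and
\[
\frac{p_{n+1}(x)}{p_n(x)}=x-J_{nn}-\sum_k\frac{r_k}{x-\zeta_k},\qquad r_k>0,\qquad \sum_kr_k=J_{n,n-1}.
\]
Evaluate this at the extreme zeros $x_-<x_+$ of $p_{n+1}$ and subtract. We find $\sum_kr_k/((x_+-\zeta_k)(\zeta_k-x_-))=1$, so that $J_{n,n-1}\le(x_+-x_-)^2/4$.

Finally, by \eqref{heine} and Lemma~\ref{lem:conf}, for $x$ larger than a suitable constant and $n$ large,
\[
p_{n+1}(x)\ge\tfrac12(x-r_0)^{n+1}-\E\big[(2\|M_1\|)^{n+1};\ \|M_1\|>x\big]>0 .
\]
So $x_+$ is bounded above. In the same way $x_-$ is bounded below.
\end{proof}

\subsection{The reverse heat flow}\label{sec:flow}

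Let $X=(X_1,X_2)$ be a pair of Hermitian matrix variables. For a scalar function $f$ and a matrix-valued function $T$, put
\[
(\nabla_jf)_{ab}=\frac{\partial f}{\partial(X_j)_{ba}},\qquad
(\nabla_j\cdot T)_{ac}=\sum_b\frac{\partial T_{bc}}{\partial(X_j)_{ba}},\qquad
\Delta f=\sum_j\Tr(\nabla_j\cdot\nabla_jf).
\]
A \emph{trace polynomial} is a linear combination of products of normalized traces of words in $X_1,X_2$. In a \emph{matrix trace polynomial}, each product is also multiplied by a word. If $f$ is a trace polynomial, then $n\nabla_jf$ is a matrix trace polynomial which does not depend on $n$. If $T$ is a matrix trace polynomial, then
\begin{equation}\label{planar}
n^{-1}\nabla_j\cdot T=\partial_jT+n^{-2}\partial_j'T ,
\end{equation}
where $\partial_j$ and $\partial'_j$ do not depend on $n$. The operator $\partial_j$ treats traces as constants and sends a word $w$ to $\sum_{w=AX_jB}(\tr A)B$. The operator $\partial_j'$ comes from differentiating the traces.

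An identity among such expressions which holds for all $n$ holds separately for each power of $n$. This is seen by replacing $X$ with $X\otimes I_m$, which leaves normalized traces unchanged.

Let $G=(G_1,G_2)$ be independent GUE matrices with entries of variance $1/n$.

\begin{proposition}\label{prop:flow} (Gaussian component:)
There is $t>0$ such that for large $n$ there is a random pair $Y$, independent of $G$, with a smooth density $u$ on $\B(r_0+3)$ and the following properties.
\begin{itemize}
\item[(a)] The pairs $M$ and $\widehat M=Y+\sqrt t\,G$ can be coupled so that $\Prob(M\ne\widehat M)=O(n^{-2})$. Also $\Prob(Y\notin\B(r_0+1))=O(e^{-cn})$.
\item[(b)] Put $\D_j^\pm T=X_jT\pm\frac tn\nabla_j\cdot T$. Then on $\B(r_0+3)$,
\[
\big\|n^{-1}\nabla_1u+V'(\D_1^-)u-\tau\D_2^-u\big\|\le Cn^{-2}u .
\]
The same holds with $1,V$ and $2,W$ exchanged.
\end{itemize}
\end{proposition}

\begin{proof}
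Let $u_0$ be the density \eqref{model}. Consider the formal power series in $s$
\[
\Phi=\log\big(e^{s\Delta/2n}Z_nu_0\big)=\sum_{g\ge0}n^{2-2g}\Phi_g(s,X).
\]
By Wick's theorem, the coefficient of $s^k$ in $\Phi_g$ is a sum over connected maps of genus $g$ with $k$ edges. Each vertex carries a monomial of the potential, some letters of which are used as half-edges. Each face contributes the normalized trace of the unused letters along it.

For $g=0,1$ there are at most $C^{k+1}$ such maps \cite{BC}. Each has at most $k+1$ vertices, and each vertex can be decorated in a bounded number of ways. So the coefficient of $s^k$ is a trace polynomial of degree $O(k+1)$ whose coefficients have total modulus at most $C^{k+1}$. Each differentiation multiplies this bound by $O(k+1)$. Therefore, for small $|s|$, the series $\Phi_0$ and $\Phi_1$ converge uniformly on $\B(r_0+5)$, with bounds independent of $n$. So do the series obtained from them by a fixed number of the operations $\partial_s$, $n\nabla_j$, $\partial_j$, $\partial_j'$. Put
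\[
u_s=Z_n^{-1}\exp\big(n^2\Phi_0(s,\cdot)+\Phi_1(s,\cdot)\big).
\]

The formal series satisfies $\partial_s\Phi=\frac1{2n}(\Delta\Phi+\sum_j\Tr(\nabla_j\Phi)^2)$. By \eqref{planar}, the terms of order $n^2$ and $n^0$ in this equation involve only $\Phi_0$ and $\Phi_1$. Hence, on $\B(r_0+5)$,
\begin{equation}\label{approxheat}
\Big|\partial_su_s-\frac1{2n}\Delta u_s\Big|\le Cn^{-2}u_s,\qquad \big\|n^{-1}\nabla_j\log u_s\big\|\le C .
\end{equation}
We let $u$ be the restriction of $u_{-t}$ to $\B(r_0+3)$, normalized to have mass one. The small number $t$ is chosen below.

(a) Let $H_s$ be Brownian motion with generator $\Delta/2n$. Let $P$ be the law of the process
\[
dX_s=dH_s+n^{-1}\nabla\log u_{-s}(X_s)\,ds,\qquad 0\le s\le t,
\]
started from $u_0$, with the drift cut off smoothly outside $\B(r_0+4)$. Choose $t$ so small that the drift moves $X$ by at most $1/4$ in norm, and that $\sup_{s\le t}\|H_s\|\le1/4$ with probability $1-O(e^{-cn})$. Let $\mathcal G$ be the event that $X_t\in\B(r_0+3)$ and $\sup_s\|X_s-X_t\|\le1$. By Lemma~\ref{lem:conf}, with $P$-probability $1-O(e^{-cn})$ the event $\mathcal G$ holds and $X_t\in\B(r_0+1)$.

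Let $\mathbb W$ be the law of Brownian motion started from Lebesgue measure. By Girsanov's theorem, It\^o's formula for $\log u_{-s}(X_s)$ and \eqref{approxheat}, on $\mathcal G$ we have
\[
\frac{dP}{d\mathbb W}=u_0(X_0)\,\frac{u_{-t}(X_t)}{u_0(X_0)}\,e^{O(n^{-2})}=u_{-t}(X_t)\big(1+O(n^{-2})\big).
\]
The measure $\mathbb W$ is invariant under time reversal. So under $Q=u_{-t}(X_t)1_{\B(r_0+3)}(X_t)\,\mathbb W$, the increments $X_{t-s}-X_t$ form a Brownian motion independent of $X_t$. In particular $\mathcal G$ has conditional $Q$-probability $1-O(e^{-cn})$ given $X_t$.

It follows that $Q$ has mass $1+O(n^{-2})$, that it gives mass $O(e^{-cn})$ to $\{X_t\notin\B(r_0+1)\}$, and that it differs from $P$ by $O(n^{-2})$ in total variation. Under $P$ the pair $X_0$ has the law of $M$. Under the normalized $Q$ it has the law of $\widehat M$. This proves (a).

(b) We have $n^{-1}\nabla_1u_0+(V'(X_1)-\tau X_2)u_0=0$. Apply $e^{s\Delta/2n}$ formally. This turns multiplication by $X_j$ into $X_j+\frac sn\nabla_j\cdot{}$, which is $\D_j^-$ for $s=-t$. Divide the resulting identity by $e^\Phi$. By \eqref{planar} we get a series in $n^{-2}$ whose constant term involves only $\Phi_0$, and this term must vanish. If $e^\Phi$ is replaced by $u_s$, the same expression is a polynomial in $n^{-2}$, with bounded coefficients and the same constant term. This proves (b).
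\end{proof}

From now on $t$ is fixed, and $M$ and $\widehat M$ are coupled as in (a).

\subsection{Loop equations and the unfolding}\label{sec:loop}

We recall some results of Biane \cite{Bia}. Let $\sigma_t$ be the semicircle law of variance $t$. For a compactly supported probability measure $\nu$, put
\[
a(\omega)=\int\frac{d\nu(\lam)}{\omega-\lam},\qquad H(\omega)=\omega+ta(\omega),\qquad
v(\xi)=\inf\Big\{v\ge0:\int\frac{d\nu(\lam)}{(\xi-\lam)^2+v^2}\le\frac1t\Big\}.
\]
Then $H$ maps the region above the curve $\xi+iv(\xi)$ conformally onto the upper half plane $\cee^+$, and it maps the curve increasingly onto $\er$. The inverse map is $\omega(z)=z-tg(z)$, where $g$ is the Cauchy transform of the free convolution $\nu\boxplus\sigma_t$. This measure has the continuous density $\im\omega(x)/(\pi t)$.

At points of the curve with $v>0$ we have $\re H'=2tv^2\int|\omega-\lam|^{-4}d\nu>0$. Now let $\nu_n\to\nu$, with supports in a fixed interval. By the implicit function theorem, the corresponding functions $\omega_n$ extend holomorphically to a fixed neighborhood of any compact subset of the bulk of $\nu\boxplus\sigma_t$, and they converge there uniformly.

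Put $d_1=\deg V'$ and $d_2=\deg W'$, so that $d_1d_2\ge3$. The next lemma is the master loop equation \cite{Ey}. The point is that it holds for all $\omega\in\cee^+$, including those below Biane's curve.

\begin{lemma}\label{lem:loop} (Loop equation beyond the physical sheet:)
For $\omega\in\cee^+$ put
\[
a=\tr(\omega-Y_1)^{-1},\qquad z=\omega+ta,\qquad \eta=\big(V'(z)-a\big)/\tau .
\]
There is a polynomial $P^Y(z,\eta)$, of degree less than $d_1$ in $z$ and less than $d_2$ in $\eta$, whose coefficients are bounded functions of $Y$ independent of $\omega$, such that
\[
\Lambda_1^Y(\omega)=a\big(W'(\eta)-\tau z\big)-P^Y(z,\eta)
\]
satisfies $\E|\Lambda_1^Y(\omega)|^2=O(n^{-2})$, locally uniformly in $\omega$.
\end{lemma}

\begin{proof}
The matrix entries of each operator $\D_j^\pm$ commute with each other. Multiply the expression in Proposition~\ref{prop:flow}(b) by a smooth $T$ supported in $\B(r_0+2)$, take the trace and integrate by parts. This gives
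\begin{equation}\label{stein}
\E\tr\big(-n^{-1}\nabla_1\cdot T+V'(\D_1^+)T-\tau\D_2^+T\big)=O(n^{-2})\sup\|T\| .
\end{equation}

Let $R=(\omega-Y_1)^{-1}$. The rule \eqref{planar} extends to words containing $R$ and $R^*$, since $dR=R\,dY_1R$. Put $D_j=Y_j+t\partial_j$. For a matrix trace polynomial $T_0$ in $Y_1,Y_2,R$, put
\[
\Lambda[T_0]=\tr\big(-\partial_1T_0+V'(D_1)T_0-\tau D_2T_0\big).
\]
We apply \eqref{stein} to $T=\chi\,\overline{\Lambda[T_0]}\,T_0$. Here $\chi$ is a smooth cutoff, equal to $1$ on $\B(r_0+1)$ and supported in $\B(r_0+2)$, whose derivatives are polynomially bounded in $n$. One can take a smooth function of $\sum_j\Tr\phi(Y_j)$ for a suitable $\phi$.

Terms containing a derivative of $\chi$ are exponentially small, by Proposition~\ref{prop:flow}(a). Terms in which a trace is differentiated are $O(n^{-2})$. What remains is $\E\chi|\Lambda[T_0]|^2$. Hence $\E|\Lambda[T_0]|^2=O(n^{-2})$. The same bound holds for the expression $\Lambda'[T_0]$ obtained by exchanging $1,V$ with $2,W$.

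Let $C_k=D_2^k1$, which is a polynomial in $Y_2$ with scalar coefficients, and put $c_k=\tr RC_k$. The definitions give
\[
\partial_1(RC_k)=aRC_k,\qquad D_1(RC_k)=zRC_k-C_k,\qquad D_2^kR=C_kR,\qquad \tr D_2(RC_k)=c_{k+1}.
\]
The second identity yields $D_1^m(RC_k)=z^mRC_k-\sum_{l<m}z^{m-1-l}D_1^lC_k$. Writing $W'(y)=\sum_kb_ky^k$, we obtain
\[
\Lambda[RC_k]=\tau\eta c_k-\tau c_{k+1}-P_k(z),\qquad
\Lambda'[R]=\sum_kb_kc_k-\tau(za-1).
\]
Here $P_k$ is a polynomial of degree less than $d_1$, with bounded coefficients independent of $\omega$.

Starting from $c_0=a$, solve the first relations for $c_1,\dots,c_{d_2}$ and substitute in the second. Put
\[
P^Y(z,\eta)=\tau^{-1}\sum_{l<k}b_k\eta^{k-1-l}P_l(z)-\tau .
\]
Then $\Lambda^Y_1$ is a linear combination of $\Lambda'[R]$ and the $\Lambda[RC_k]$, with locally bounded coefficients.
\end{proof}

We define $\Lambda_2^Y$ symmetrically. For $y\in\B(r_0+3)$, let $\mu_j^y=L_{y_j}\boxplus\sigma_t$, with distribution function $F_j^y$. Put $\bar\mu_j=\E L_{M_j}$. For a signed measure $\sigma$ let
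\[
\|\sigma\|_*^2=\int|\widehat\sigma(\xi)|^2(1+\xi^2)^{-7}\,d\xi ,
\]
so that $|\int f\,d\sigma|\le C\|f\|_{H^7}\|\sigma\|_*$. Lemma~\ref{lem:var}, applied to $e^{i\xi x}$, gives
\begin{equation}\label{sob}
\E\|L_{M_j}-\bar\mu_j\|_*^2=O(n^{-2}).
\end{equation}

By \cite[Theorem 1.1]{CGP} we have $|\E\tr f(y_j+\sqrt t\,G_j)-\int f\,d\mu_j^y|\le Cn^{-2}\|f\|_{C^6}$, uniformly for bounded $y$. Together with the Gaussian Poincar\'e inequality, this gives $\E\|L_{\widehat M_j}-\mu_j^Y\|_*^2=O(n^{-2})$. Using \eqref{sob} and Proposition~\ref{prop:flow}(a), we conclude that $\E\|\mu_j^Y-\bar\mu_j\|_*^2=O(n^{-2})$.

Exhaust $\cee^+$ by compact sets $\Omega_m$. By Lemma~\ref{lem:loop} we can choose weights $\kappa_m>0$ such that
\[
\N(y)^2=1+n^2\sum_j\Big(\|\mu_j^y-\bar\mu_j\|_*^2+\sum_m\kappa_m\int_{\Omega_m}|\Lambda_j^y(\omega)|^2\,d^2\omega\Big)
\]
satisfies $\E\N(Y)^2\le C$. Since $\Lambda_j^y$ is holomorphic, it is $O(\N(y)/n)$ locally uniformly. We put
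\[
\mathcal Y_n=\{y:\N(y)\le n^{3/4}\},\qquad\text{so that}\qquad \Prob(Y\notin\mathcal Y_n)=O(n^{-3/2}).
\]

Uniformly on $\mathcal Y_n$ we have $\mu_j^y\to\mu_j$. Free convolution with $\sigma_t$ is continuous and injective. By compactness, $L_{y_j}$ therefore converges uniformly to a measure $\nu_j$ with $\nu_j\boxplus\sigma_t=\mu_j$. In particular $\mu_j$ has a continuous density.

Now choose a deterministic $y^*=y^*_n$ with $\N(y^*)^2\le\E\N(Y)^2$, and \emph{define}
\[
F_{j,n}=F_j^{y^*}.
\]
By Biane's results these functions are analytic and converge to $F_j$ as required. Property \eqref{meancount} is checked in Section~\ref{sec:main}.

\begin{proposition}\label{prop:unfold} (Rigidity of the conditional density:)
For each $k$ and $I$, for large $n$ and all $y\in\mathcal Y_n$,
\[
n\,\|F_j^y-F_{j,n}\|_{C^k(I)}\le C\N(y).
\]
\end{proposition}

\begin{proof}
Take $j=1$. It suffices to consider an arbitrary sequence $y=y_n\in\mathcal Y_n$, and we may pass to subsequences. Put $\epsilon=\N(y)/n$, which tends to zero. The superscripts $y$ and $*$ refer to $y$ and $y^*$, and $a,g$ without superscript refer to $\nu_1,\mu_1$.

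We first compare the polynomials $P^y$ and $P^*$. Fix $z\in\cee^+$. The definition of $\N$ gives $g^y(z)-g^*(z)=O(\epsilon)$. Use $\Lambda_1^y=O(\epsilon)$ at $\omega^y(z)$ and $\Lambda_1^*=O(\epsilon)$ at $\omega^*(z)$, and subtract. We get
\[
(P^y-P^*)\big(z,\eta^*(z)\big)=O(\epsilon),\qquad \eta^*(z)=\big(V'(z)-g^*(z)\big)/\tau .
\]
Now $\eta^*$ converges to $\eta=(V'-g)/\tau$. The functions $z^i\eta(z)^l$ with $i<d_1$ and $l<d_2$ have distinct orders of growth $i+d_1l$ at infinity, so they are linearly independent. Evaluation at finitely many suitable points $z$ then shows that the coefficients of $P^y-P^*$ are $O(\epsilon)$.

Next we compare $a^y$ and $a^*$. Define
\[
Q^*(\omega,\alpha)=\alpha\big(W'(\eta)-\tau z\big)-P^*(z,\eta),\qquad z=\omega+t\alpha,\quad \eta=\big(V'(z)-\alpha\big)/\tau .
\]
By the first step, both $Q^*(\omega,a^y(\omega))$ and $Q^*(\omega,a^*(\omega))$ are $O(\epsilon)$, locally uniformly on $\cee^+$. Along a subsequence, $Q^*$ converges to a polynomial $Q$ of the same form. Since $a^y$ and $a^*$ both converge to $a$, subtraction gives
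\begin{equation}\label{stab}
\big(a^y(\omega)-a^*(\omega)\big)\big(\partial_\alpha Q(\omega,a(\omega))+o(1)\big)=O(\epsilon).
\end{equation}

As $\omega\to i\infty$, we have $a\sim1/\omega$, $\eta\asymp\omega^{d_1}$ and $\partial_\alpha\eta=O(\omega^{d_1-1})$. The term $W'(\eta)-\tau z$ in $\partial_\alpha Q$ has exact order $\omega^{d_1d_2}$, because $d_1d_2>1$. By the degree bounds, all other terms are $O(\omega^{d_1d_2-2})$. So the holomorphic function $\partial_\alpha Q(\omega,a(\omega))$ has only isolated zeros in $\cee^+$. Apply \eqref{stab} on circles avoiding these zeros, and use the maximum principle. We obtain $a^y-a^*=O(\epsilon)$ locally uniformly on all of $\cee^+$.

By the implicit function theorem, $\omega^y-\omega^*=O(\epsilon)$ on a complex neighborhood of $I$. So the densities of $\mu_1^y$ and $\mu_1^*$ differ by $O(\epsilon)$ in $C^k(I)$. Finally, test $\mu_1^y-\mu_1^*$ against a smooth step function whose transition lies inside a given component of $I$. This shows that an average of $F_1^y-F_{1,n}$ over that component is $O(\epsilon)$, and the proposition follows.
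\end{proof}

\subsection{The conditional correlation kernel}\label{sec:kernel}

Below, $\eps$ and $\eps'$ range over $\{+,-\}$.

\begin{proposition}\label{prop:kernel} (The kernel on macroscopic intervals:)
Let $y\in\mathcal Y_n$ and $F=F_j^y$. For large $n$, the eigenvalues of $y_j+\sqrt t\,G_j$ in $I$ form a determinantal process with kernel
\begin{equation}\label{kernel}
\frac{\sin\pi n(F(x)-F(x'))}{\pi(x-x')}+\sum_{\eps,\eps'}e^{i\pi n(\eps F(x)-\eps'F(x'))}B_{\eps\eps'}(x,x').
\end{equation}
The functions $B_{\eps\eps'}$ are bounded in $C^2(I\times I)$, uniformly in $n$ and $y$.
\end{proposition}

\begin{proof}
Let $\nu=L_{y_j}$ and $f_x(w)=(w-x)^2/2t+\int\log(w-\lam)\,d\nu(\lam)$, so that $f_x'=(H-x)/t$. By \cite[(2.18)]{Joh}, a correlation kernel is
\[
K(x,x')=\frac n{(2\pi i)^2t}\oint_\gamma d\zeta\int_\Gamma dw\,\frac{e^{n(f_{x'}(w)-f_x(\zeta))}}{w-\zeta}.
\]
Here $\gamma$ encircles the atoms of $\nu$ positively, and $\Gamma$ is an upward vertical line to the right of $\gamma$. The integral of $\partial_w+\partial_\zeta$ applied to the integrand vanishes. This gives
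\begin{equation}\label{integrable}
(x-x')K(x,x')=\frac n{4\pi^2t}\oint_\gamma d\zeta\int_\Gamma dw\;e^{n(f_{x'}(w)-f_x(\zeta))}\,\frac{H(w)-H(\zeta)}{w-\zeta}.
\end{equation}
The last factor equals $1-t\int(w-\lam)^{-1}(\zeta-\lam)^{-1}d\nu(\lam)$. The integrand is entire in $w$, so the contours may now cross.

The saddle points of $f_x$ are $\omega_+(x)=\omega(x)$ and $\omega_-(x)=\overline{\omega(\bar x)}$. The values $S_\pm(x)=f_x(\omega_\pm(x))$ are holomorphic near $I$, with $S'_\pm=(x-\omega_\pm)/t$. Hence $S_\pm=U\mp i\pi\theta$, where $U$ and $\theta$ are real on $I$ and $\theta-F$ is constant on each component. We replace $K$ by the equivalent kernel $K^\sharp=e^{n(U(x)-U(x'))}K$.

It suffices to establish \eqref{kernel} on a square of fixed size around each point $(x_0,x_0')\in I\times I$, and then to use a partition of unity. Take for $\gamma$ the boundary of $\{|\im\zeta|<v(\re\zeta)\}$, and for $\Gamma$ the vertical line through $\omega(x_0')$. Along these contours,
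\[
\frac d{d\xi}\re f_{x_0}(\xi+iv(\xi))=\frac{H-x_0}t,\qquad
\frac\partial{\partial v}\re f_{x_0'}(\xi+iv)=v\Big(\int\frac{d\nu(\lam)}{(\xi-\lam)^2+v^2}-\frac1t\Big).
\]
So $\re f_{x_0}$ increases along $\gamma$ away from $\omega_\pm(x_0)$, and $\re f_{x'_0}$ decreases along $\Gamma$ away from $\omega_\pm(x_0')$.

Near the saddle points all data converge as $n\to\infty$, and the saddles are nondegenerate. Let $\gamma_\pm$ and $\Gamma_\pm$ be the parts of the contours in small fixed discs around the saddles. Outside these parts we have $\re f_{x_0}\ge U(x_0)+c$ on $\gamma$, and $\re f_{x'_0}\le U(x'_0)-c$ on $\Gamma$, with Gaussian decay at infinity.

The other factors cost at most a power of $n$. Indeed, $\gamma$ is bounded and meets each nonreal horizontal line in at most $2n$ points, so it has length $O(n)$. On $\gamma$ we have $|\zeta-\lam|\ge\sqrt{t/n}$ for every atom $\lam$. On $\Gamma$, the polynomial $\det(w-y_j)/(w-\lam)$ increases in modulus with $|\im w|$, so the part $|\im w|\le1/n$ is controlled by its endpoints.

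These estimates persist, with $c/2$ in place of $c$, for $x,x'$ in small complex discs around $x_0,x'_0$. On these discs we therefore have
\begin{equation}\label{fourterms}
(x-x')K^\sharp(x,x')=\sum_{\eps,\eps'}e^{i\pi n(\eps\theta(x)-\eps'\theta(x'))}A_{\eps\eps'}(x,x')+O(e^{-c'n}),
\end{equation}
with a holomorphic error term, where
\[
A_{\eps\eps'}=\frac n{4\pi^2t}\int_{\gamma_\eps}d\zeta\int_{\Gamma_{\eps'}}dw\;e^{n(f_{x'}(w)-S_{\eps'}(x'))}\,e^{-n(f_x(\zeta)-S_\eps(x))}\,\frac{H(w)-H(\zeta)}{w-\zeta}.
\]
The functions $A_{\eps\eps'}$ are holomorphic and uniformly bounded. To see this, deform the arcs through $\omega_\eps(x)$ and $\omega_{\eps'}(x')$; each integration then contributes $O(n^{-1/2})$.

If $x_0\ne x_0'$, we divide \eqref{fourterms} by $x-x'$. The error term and the sine term in \eqref{kernel} can both be absorbed in the $B_{\eps\eps'}$, and we are done.

Let $x_0=x'_0$. We claim that
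\begin{equation}\label{diagvalue}
A_{\eps\eps'}(x,x)=\frac{\eps\,\delta_{\eps\eps'}}{2\pi i}+O(e^{-c'n}).
\end{equation}
Put $\Psi(w)=\int_{\gamma_\eps}e^{-n(f_x(\zeta)-S_\eps(x))}(w-\zeta)^{-1}d\zeta$. Use $H(w)-H(\zeta)=t(f_x'(w)-f_x'(\zeta))$ and integrate by parts in $\zeta$. Up to exponentially small endpoint terms, we find
\[
4\pi^2A_{\eps\eps'}(x,x)=\int_{\Gamma_{\eps'}\setminus\gamma_\eps}\frac d{dw}\Big(e^{n(f_x(w)-S_{\eps'}(x))}\Psi(w)\Big)\,dw .
\]
If $\eps\ne\eps'$, only the endpoints contribute. If $\eps=\eps'$, the arcs cross once, and the jump of $\Psi$ contributes $-2\pi i\eps$ by Plemelj's formula. This proves \eqref{diagvalue}.

Subtract $\pi^{-1}\sin\pi n(\theta(x)-\theta(x'))$ from \eqref{fourterms}. The result is a sum of four terms with amplitudes $A_{\eps\eps'}(x,x')-A_{\eps\eps'}(x,x)$, plus a remainder. By \eqref{diagvalue} and Cauchy's estimates, the remainder and its derivatives are exponentially small on a smaller real square. It vanishes for $x=x'$, because all other terms do. We may thus divide by $x-x'$ and absorb the remainder in $B_{++}$.
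\end{proof}

\subsection{Comparison of determinantal processes}\label{sec:fock}

We use the description of determinantal processes by quasi-free states, see \cite{Lyt}. Let $\psi^*(f)$ and $\psi(f)$ be the creation and annihilation operators on the antisymmetric Fock space over an $L^2$ space. They have norm $\|f\|$ and satisfy $\{\psi(f),\psi^*(g)\}=\langle f,g\rangle$. For a trace class operator $K$, the formula
\[
\varphi_K\big(\psi^*(f_1)\cdots\psi^*(f_m)\psi(g_m)\cdots\psi(g_1)\big)=\det\big(\langle g_i,Kf_k\rangle\big)_{i,k=1}^m
\]
defines a linear functional on the span of these monomials. If $0\le K\le1$, it extends to a normal state on all bounded operators.

For a set $E$ of configurations in a region $J$, let $1_E$ be multiplication by the indicator that the points in $J$ form a configuration in $E$. For a bounded operator $X$, put
\[
\mathcal S_{u,v}X=\{\psi(u),[X,\psi^*(v)]\},\qquad\text{so that}\qquad \|\mathcal S_{u,v}\|\le4\|u\|\,\|v\| .
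\]

Trace norm bounds between quasi-free \emph{states} are known, see \cite{BMEL}. In the next lemma only one of the two kernels is Hermitian.

\begin{lemma}\label{lem:fock} (Perturbation of a Hermitian kernel:)
Let $0\le K_0\le1$ be trace class. Let $K=K_0+\sum_m|v_m\rangle\langle u_m|$, with $r=\sum_m\|u_m\|\|v_m\|<\infty$. Suppose that the restriction of $K$ to $J$ is the kernel of a point process $P$. Then
\begin{equation}\label{fockformula}
P(E)=\varphi_{K_0}\Big(\prod_m(1+\mathcal S_{u_m,v_m})\,1_E\Big).
\end{equation}
In particular, $P$ is within $e^{4r}-1$ in total variation of the process on $J$ with kernel $K_0$.
\end{lemma}

\begin{proof}
Applied to a monomial as above, $\mathcal S_{u,v}$ deletes one factor $\psi(g_i)$ and one factor $\psi^*(f_k)$ in all possible ways, with coefficient $(-1)^{i+k}\langle g_i,v\rangle\langle u,f_k\rangle$. The expansion of a determinant under a rank one perturbation therefore gives
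\[
\varphi_{K'+|v\rangle\langle u|}=\varphi_{K'}\circ(1+\mathcal S_{u,v})
\]
for any $K'$. The product in \eqref{fockformula} converges in norm. So $\varphi=\varphi_{K_0}\circ\prod_m(1+\mathcal S_{u_m,v_m})$ is a normal functional. It agrees with $\varphi_K$ on monomials, and $\|\varphi-\varphi_{K_0}\|\le e^{4r}-1$.

Let $0\le g\le1$ be a function equal to $1$ outside $J$, and let $\widehat g$ be multiplication by $\prod_ig(x_i)$. Let $\Pi_l$ be finite rank projections increasing to the identity. Diagonalize $\Pi_l(g-1)\Pi_l=\sum_kt_k|e_k\rangle\langle e_k|$. The second quantization of $1+\Pi_l(g-1)\Pi_l$ is $\prod_k(1+t_k\psi^*(e_k)\psi(e_k))$, and on it $\varphi$ takes the value $\det(1+\Pi_l(g-1)\Pi_lK)$.

These second quantizations are contractions, and they converge strongly to $\widehat g$. Hence $\varphi(\widehat g)=\det(1+(g-1)K)$. The complex measure $E\mapsto\varphi(1_E)$ thus has the same generating functional as $P$, and so it equals $P$.
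\end{proof}

Let $J\subset(0,1)$ be a fixed finite union of compact intervals. We say that a kernel on $J$ is of \emph{sine type with bound $\beta$} if it has the form
\begin{equation}\label{sinetype}
\frac{\sin\pi n(s-s')}{\pi(s-s')}+\sum_{\eps,\eps'}e^{i\pi n(\eps s-\eps's')}B_{\eps\eps'}(s,s'),\qquad \|B_{\eps\eps'}\|_{C^2(\tee^2)}\le\beta .
\end{equation}

\begin{proposition}\label{prop:compare} (Kernels of sine type:)
Let $P$ be a point process on $J$ with a kernel of sine type with bound $\beta\ge1$.
\begin{itemize}
\item[(a)] For every Borel set $A\subset J$ we have $\TV(P|_A,\Sine_n|_A)\le C\min(1,\beta|A|)$.
\item[(b)] For every $\kappa>0$ there are $C$ and $n_0$, depending only on $\kappa$, $\beta$ and $J$, such that
\[
P(E)\le C\,\CUE_n(E)^{1/2}+\kappa
\]
for all $n\ge n_0$ and all events $E$ on $J$.
\end{itemize}
\end{proposition}

\begin{proof}
By the Cauchy-Schwarz inequality, the Fourier coefficients of $B_{\eps\eps'}$ satisfy
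\begin{equation}\label{fouriertail}
\sum_{k}|\widehat B_{\eps\eps'}(k)|\le C\beta,\qquad \sum_{|k|>L}|\widehat B_{\eps\eps'}(k)|\le C\beta/L .
\end{equation}
So on $L^2(A)$ the second term in \eqref{sinetype} is a sum of rank one operators with $r\le C\beta|A|$. Part (a) follows from Lemma~\ref{lem:fock}.

For (b), put $e_k(s)=e^{2\pi iks}$, and let $\Pi_n$ be the projection of $L^2(\tee)$ onto the span of $e_0,\dots,e_{n-1}$. After conjugation by $e^{i\pi(n-1)s}$, the CUE kernel becomes $\Pi_n$. The function $1/\sin\pi(s-s')-1/\pi(s-s')$ is smooth near $J\times J$. So after the same conjugation, the kernel of $P$ is the restriction to $J$ of
\[
\Pi_n+\sum_{p,q\in\{0,1\}}1_J(s)\,e_n(s)^p\,\widetilde B_{pq}(s,s')\,\overline{e_n(s')}^{\,q}\,1_J(s'),
\]
where the $\widetilde B_{pq}$ also satisfy \eqref{fouriertail}. Moreover $\varphi_{\Pi_n}(X)=\langle\Omega,X\Omega\rangle$, where $\Omega=\psi^*(e_0)\cdots\psi^*(e_{n-1})|0\rangle$.

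Expand the $\widetilde B_{pq}$ in Fourier series and apply \eqref{fockformula}. By \eqref{fouriertail}, we may keep a fixed finite number of factors, at the price of an error $\kappa/2$. What remains is a combination, with bounded coefficients, of a fixed number of terms
\[
\langle\Omega,\mathsf A\,1_E\,\mathsf B\,\Omega\rangle .
\]
Here $\mathsf A$ and $\mathsf B$ are products of boundedly many operators $\psi(e_n^pf)$ or $\psi^*(e_n^pf)$, with $p\in\{0,1\}$ and $f$ in a fixed finite subset of $L^2(J)$.

We claim that for every $\kappa'>0$ there is a product $\mathsf B'$ of the same kind, but with fixed functions in $L^2(\tee\setminus J)$, such that $\|\mathsf B\Omega\mp\mathsf B'\Omega\|\le\kappa'$ for large $n$. Consider first a single factor. We have
\[
\|\psi(h)\Omega\|=\|\Pi_nh\|,\qquad \|\psi^*(h)\Omega\|=\|(1-\Pi_n)h\| .
\]
As $n\to\infty$, the operators $\Pi_n$ and $\overline{e_n}\,\Pi_ne_n$ converge strongly to the projections $\Pi_+$ and $\Pi_-$ onto the nonnegative and the negative Fourier modes.

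A function in the range of $\Pi_+$ or $\Pi_-$ which vanishes on $\tee\setminus J$ is zero, by the theorem of F. and M. Riesz. Hence $\Pi_\pm L^2(\tee\setminus J)$ is dense in the range of $\Pi_\pm$. So we can choose $f'\in L^2(\tee\setminus J)$ for which the required one of $\|\Pi_\pm(f-f')\|$ is as small as we like. Taking $h=e_n^p(f-f')$ proves the claim for one factor.

For a product $\mathsf B=\mathsf b\mathsf B_1$, first approximate $\mathsf B_1\Omega$ by $\pm\mathsf B_1'\Omega$. Since the supports are disjoint, $\mathsf b\mathsf B_1'\Omega=\pm\mathsf B_1'\mathsf b\Omega$. Then approximate $\mathsf b\Omega$, with an error that is small compared to $1/\|\mathsf B_1'\|$. This proves the claim.

The operator $\mathsf B'$ has norm bounded independently of $n$, and it commutes with $1_E$. Therefore
\[
|\langle\Omega,\mathsf A1_E\mathsf B\Omega\rangle|\le\|\mathsf A\|\big(\|\mathsf B'\|\,\|1_E\Omega\|+\kappa'\big).
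\]
Since $\|1_E\Omega\|^2=\CUE_n(E)$, part (b) follows by taking $\kappa'$ small.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:contig} and \ref{thm:tv}}\label{sec:main}

Choose a fixed set $J_j$ as above which contains $F_j(I_j)$ in its interior and lies in the image of the bulk under $F_j$. For large $n$ it contains $F_{j,n}(I_j)$. We apply Propositions~\ref{prop:unfold} and \ref{prop:kernel} on a slightly larger part of the bulk.

Condition on $Y=y\in\mathcal Y_n$. The spectra of $\widehat M_1$ and $\widehat M_2$ are then independent. In \eqref{kernel} write $nF_j^y=nF_{j,n}+h$, where $\|h\|_{C^3}\le C\N(y)$ by Proposition~\ref{prop:unfold}. Change variables by $s=F_{j,n}(x)$. The functions
\[
\frac{e^{\pm i\pi(h(x)-h(x'))}}{(x-x')\sqrt{F_{j,n}'(x)F_{j,n}'(x')}}-\frac1{s-s'}
\]
are smooth across the diagonal, with $C^2$ norm $O(\N(y)^3)$. So the unfolded eigenvalues of $\widehat M_j$ form a process $P_j^y$ on $J_j$ whose kernel is of sine type with bound $C\N(y)^3$.

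Put $\delta=|A_1|+|A_2|$. By Proposition~\ref{prop:compare}(a), the distance in Theorem~\ref{thm:tv} is at most
\[
\Prob(M\ne\widehat M)+\Prob(Y\notin\mathcal Y_n)+C\,\E\min(1,\N(Y)^3\delta)\le Cn^{-3/2}+C\delta^{2/3}\,\E\N(Y)^2 .
\]
This proves Theorem~\ref{thm:tv}.

For Theorem~\ref{thm:contig}, fix $L$ and let $\N(y)\le L$. Apply Proposition~\ref{prop:compare}(b) to each factor in turn, using the theorems of Fubini and Jensen. For any $\kappa,\kappa'>0$ and large $n$ we get
\[
(P_1^y\otimes P_2^y)(E_n)\le\kappa+C_{\kappa}\Big(\kappa'+C_{\kappa'}\,(\CUE_n\otimes\CUE_n)(E_n)^{1/2}\Big)^{1/2}.
\]
Let $n\to\infty$, then $\kappa'\to0$, then $\kappa\to0$. The left side tends to zero, uniformly for $\N(y)\le L$. Since $\Prob(\N(Y)>L)\le C/L^2$ and $L$ is arbitrary, the implication in Theorem~\ref{thm:contig} follows.

It remains to check \eqref{meancount}. On the diagonal, the kernel \eqref{kernel} equals $n(F_j^y)'+O(1)$. Average over $y\in\mathcal Y_n$ and use Proposition~\ref{prop:unfold}. The events $Y\notin\mathcal Y_n$ and $M\ne\widehat M$ contribute a total mass $O(n^{-1/2})$. So on $I$ the one-point function of $M_j$ equals
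\begin{equation}\label{onepoint}
nF_{j,n}'+O(1)+r_n,\qquad \int_I|r_n|=O(n^{-1/2}),\qquad \sup_I|r_n|=O(n^4).
\end{equation}
The last bound comes from Lemma~\ref{lem:conf}. Now write $1_{(-\infty,x]}$ as a smooth step function plus a bounded function supported in $I$. For the first part use $\|\mu_j^{y^*}-\bar\mu_j\|_*=O(1/n)$ and Lemma~\ref{lem:conf}. For the second part use \eqref{onepoint}. This gives \eqref{meancount}. \hfill$\square$

\section{Applications}\label{sec:appl}

\subsection{Local statistics}\label{sec:sine}

\begin{corollary} (Sine process limit and decoupling:)
Let $x_j$ be any point in the bulk of $M_j$. The two point processes $\{n\rho_j(x_j)(\lam-x_j):\lam\text{ an eigenvalue of }M_j\}$, $j=1,2$, converge jointly in law to independent sine processes of density one.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:tv} with $A_j=[x_j-L/n,x_j+L/n]$, for arbitrary fixed $L$. On this set $n(F_{j,n}(x)-F_{j,n}(x_j))=n\rho_j(x_j)(x-x_j)+o(1)$, and the sine process is translation invariant.
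\end{proof}

\subsection{Proof of Theorem~\ref{thm:max}}\label{sec:extreme}

Let $\ell(s)$ be the real part, or plus or minus the imaginary part, of $\log(1-e^{2\pi is})$. For the points of $\CUE_n$ put $\mathcal Z_n(s)=\sum_k\ell(s-\theta_k)$. The theorem of Chhaibi, Madaule and Najnudel \cite{CMN} states that
\begin{equation}\label{cmn}
\sup_{s\in\tee}\mathcal Z_n(s)=m_n+O_{\Prob}(1).
\end{equation}
We also use that $\E|\sum_ke^{2\pi ip\theta_k}|^2\le|p|$ for integers $p\ne0$ \cite{DE}. Consequently, centered linear statistics of the CUE are $O_{\Prob}(1)$, uniformly over test functions in a bounded subset of $C^2(\tee)$.

We need \eqref{cmn} on an arc. The next lemma deduces this from Lemma~\ref{lem:fock}.

\begin{lemma}\label{lem:arc} (The CUE on an arc:)
For every arc $J$ of positive length, $\sup_J\mathcal Z_n=m_n+O_{\Prob}(1)$.
\end{lemma}

\begin{proof}
Only the lower bound needs proof. Let $\ell_0$ be the singular part of $\ell$, that is, $\log|s|$ or $\pm\pi1_{s>0}$. Fix a smooth $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac34,\frac34]$. For a configuration $\xi$ and $N>0$ put
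\[
\mathcal M_N(\xi)=\sup_{|s|\le1/2}\int\chi(x)\,\ell_0(s-x)\,\big(\xi(dx)-N\,dx\big).
\]
Let $\xi$ be obtained by rescaling the CUE points in $[s_0-\delta,s_0+\delta]$ to $[-1,1]$, and let $N=\delta n$. Suppose that $\delta\le1/4$ stays away from zero. The two fields differ by smooth linear statistics, so
\begin{equation}\label{localize}
\mathcal M_N(\xi)-m_N=\sup_{|s-s_0|\le\delta/2}\mathcal Z_n(s)-m_n+O_{\Prob}(1).
\end{equation}

On this window, the difference of the CUE and sine kernels is $\sin\pi n(s-s')$ times an odd analytic function of $s-s'$. Expanding that function in powers of $s-s_0$ and $s'-s_0$ gives a sum of rank one operators with $r=O(\delta^2)$. By Lemma~\ref{lem:fock}, the two processes are within $C\delta^2$ in total variation.

On the other hand, by rotation invariance, the supremum over $|s-s_0|\le\delta/2$ is within $1$ of the global one with probability at least $\delta$. Fix $\delta_0$ so small that $q=\delta_0-C\delta_0^2>0$. Given $N$, take $n=\lceil N/\delta_0\rceil$ and $\delta=N/n$. Then \eqref{cmn} and \eqref{localize} give
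\begin{equation}\label{positive}
\liminf\ \Sine_N\big(\mathcal M_N\ge m_N-L\big)\ge q\qquad\text{whenever }N\to\infty\text{ and }L\to\infty .
\end{equation}

Now fix $k$ distinct points inside $J$, and windows of length $2\delta$ around them. On the union of the windows, the CUE kernel differs from the direct sum of $k$ sine kernels by a sum of rank one operators with $r\le C_k\delta$. So up to an error $O_k(\delta)$ in total variation, the windows carry independent sine processes. By \eqref{localize} and \eqref{positive}, for any $L_n\to\infty$,
\[
\limsup_{n\to\infty}\Prob\Big(\sup_J\mathcal Z_n<m_n-L_n\Big)\le(1-q)^k+O_k(\delta).
\]
Let $\delta\to0$ and then $k\to\infty$.
\end{proof}

\textit{Proof of Theorem~\ref{thm:max}.}
Write $F_n=F_{j,n}$. Choose a compact interval $I'$ in the bulk which contains $I$ in its interior. Choose a smooth $\chi$, equal to $1$ near $F_j(I)$ and supported in the interior of $F_j(I')$. For a configuration $\xi$ put
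\[
\mathcal Z^\xi(s)=\int\chi(\theta)\,\ell(s-\theta)\,\big(\xi(d\theta)-n\,d\theta\big).
\]
For the CUE, $\mathcal Z^\xi-\mathcal Z_n$ is a smooth centered linear statistic, so it is $O_{\Prob}(1)$ uniformly on $F_n(I)$. For large $n$, the arc $F_n(I)$ lies between two fixed arcs. Lemma~\ref{lem:arc} therefore gives
\begin{equation}\label{transfer}
\sup_{s\in F_n(I)}\mathcal Z^\xi(s)=m_n+O_{\Prob}(1)
\end{equation}
for the CUE. Tightness of a sequence $T_n$ means that $\Prob(|T_n|>L_n)\to0$ whenever $L_n\to\infty$. So by Theorem~\ref{thm:contig}, \eqref{transfer} also holds for $\xi=\Xi_j(I')$.

We have $X_n(x)=\Tr\phi_x(M_j)$, where $\phi_x(\lam)$ is $\log|x-\lam|$ or $\pm\pi1_{\lam\le x}$. Choose $\ell$ with the same singularity, and write
\[
\phi_x(\lam)=\chi(F_n(\lam))\,\ell\big(F_n(x)-F_n(\lam)\big)+f_x(\lam).
\]
The function $f_x$ is smooth, with derivatives bounded on compact sets uniformly in $n$ and $x\in I$. It grows at most logarithmically. With $\xi=\Xi_j(I')$ we have
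\[
X_n(x)-\E X_n(x)=\mathcal Z^\xi(F_n(x))-\E\mathcal Z^\xi(F_n(x))+\big(\Tr f_x(M_j)-\E\Tr f_x(M_j)\big).
\]
The last bracket is $O_{\Prob}(1)$ uniformly in $x$, by \eqref{sob} and Lemma~\ref{lem:conf}. The expectation of $\mathcal Z^\xi$ is $O(1)$ by \eqref{onepoint}. Indeed, treating $|x-\lam|<n^{-5}$ separately, the term $r_n$ contributes $O(n^{-1/2}\log n)$. Thus
\[
\sup_{x\in I}\big|X_n(x)-\E X_n(x)-\mathcal Z^\xi(F_n(x))\big|=O_{\Prob}(1),
\]
and \eqref{FHK} follows from \eqref{transfer}.

For \eqref{chaos}, take $\ell=\re\log(1-e^{2\pi is})$ and $0<\gamma<2$. By \cite{Webb,NSW}, the measure $e^{\gamma\mathcal Z_n}ds/\E e^{\gamma\mathcal Z_n}$ converges in law to a multiplicative chaos, which almost surely gives positive finite mass to every arc. By \cite{KS}, $\E e^{\gamma\mathcal Z_n}\asymp n^{\gamma^2/4}$. Hence $\log\int_Je^{\gamma\mathcal Z_n}ds-\frac{\gamma^2}4\log n$ is tight for every arc $J$. This statement transfers exactly as \eqref{transfer} did, since $F_n'$ is bounded above and below on $I$. \hfill$\square$

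\section{Concluding remarks}\label{sec:concl}

The proofs of Propositions~\ref{prop:flow}(a), \ref{prop:kernel} and \ref{prop:compare} use very little of the form of the interaction. They require only a polynomial potential, norms that are bounded with exponentially high probability, and convergence of the spectral measures. For such multi-matrix models they give the comparison with the CUE conditionally on $Y$, with the random unfolding $F_j^Y$. It is the deterministic unfolding that relies on the structure of \eqref{model}, through Lemmas~\ref{lem:var} and \ref{lem:loop}. We have not extended this step to matrices coupled in a chain.

Theorem~\ref{thm:contig} gives contiguity in one direction only, and we do not prove the converse. We also leave open the limit law of the tight term in \eqref{FHK}. By analogy with \cite{PZ} it should be a randomly shifted Gumbel law, and with several cuts the shift may oscillate with $n$.

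\begin{thebibliography}{99}\small

\bibitem{AZ} F. Augeri and O. Zeitouni, Maximum of the characteristic polynomial of random Jacobi matrices, arXiv:2512.13289.

\bibitem{BGI} C. Becchi, S. Giusto and C. Imbimbo, The Wilson-Polchinski renormalization group equation in the planar limit, arXiv:hep-th/0202155.

\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).

\bibitem{BC} E.A. Bender and E.R. Canfield, The asymptotic number of rooted maps on a surface, J. Combin. Theory Ser. A 43 (1986).

\bibitem{Bia} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997).

\bibitem{BMEL} L. Bittel, A.A. Mele, J. Eisert and L. Leone, Optimal trace-distance bounds for free-fermionic states: testing and improved tomography, arXiv:2409.17953.

\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, arXiv:2312.13335.

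\bibitem{BH} E. Br\'ezin and S. Hikami, Correlations of nearby levels induced by a random potential, Nuclear Phys. B 479 (1996).

\bibitem{CMN} R. Chhaibi, T. Madaule and J. Najnudel, On the maximum of the C$\beta$E field, Duke Math. J. 167 (2018).

\bibitem{CGP} B. Collins, A. Guionnet and F. Parraud, On the operator norm of non-commutative polynomials in deterministic matrices and iid GUE matrices, arXiv:1912.04588.

\bibitem{Del} S. Delvaux, Average characteristic polynomials in the two-matrix model, arXiv preprint (2010).

\bibitem{DE} P. Diaconis and S.N. Evans, Linear functionals of eigenvalues of random matrices, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{DGK} M. Duits, D. Geudens and A.B.J. Kuijlaars, A vector equilibrium problem for the two-matrix model in the quartic/quadratic case, Nonlinearity 24 (2011).

\bibitem{DK} M. Duits and A.B.J. Kuijlaars, Universality in the two-matrix model: a Riemann-Hilbert steepest-descent analysis, Comm. Pure Appl. Math. 62 (2009).

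\bibitem{DKM} M. Duits, A.B.J. Kuijlaars and M.Y. Mo, The Hermitian two matrix model with an even quartic potential, Mem. Amer. Math. Soc. 217 (2012).

\bibitem{EMcL} N.M. Ercolani and K.T.-R. McLaughlin, Asymptotics and integrable structures for biorthogonal polynomials associated to a random two-matrix model, Physica D 152/153 (2001).

\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J.A. Ram\'{\i}rez, B. Schlein and H.-T. Yau, Bulk universality for Wigner matrices, Comm. Pure Appl. Math. 63 (2010).

\bibitem{Ey} B. Eynard, Large-$N$ expansion of the 2-matrix model, J. High Energy Phys. (2003).

\bibitem{EM} B. Eynard and M.L. Mehta, Matrices coupled in a chain I: eigenvalue correlations, J. Phys. A 31 (1998).

\bibitem{FG} A. Figalli and A. Guionnet, Universality in several-matrix models via approximate transport maps, Acta Math. 217 (2016).

\bibitem{FHK} Y.V. Fyodorov, G.A. Hiary and J.P. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).

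\bibitem{FS} Y.V. Fyodorov and N.J. Simm, On the distribution of the maximum value of the characteristic polynomial of GUE random matrices, Nonlinearity 29 (2016).

\bibitem{Gui} A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, Comm. Math. Phys. 244 (2004).

\bibitem{Joh} K. Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, Comm. Math. Phys. 215 (2001).

\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, J. Multivariate Anal. 10 (1980).

\bibitem{KS} J.P. Keating and N.C. Snaith, Random matrix theory and $\zeta(1/2+it)$, Comm. Math. Phys. 214 (2000).

\bibitem{KMcL} A.B.J. Kuijlaars and K.T.-R. McLaughlin, A Riemann-Hilbert problem for biorthogonal polynomials, J. Comput. Appl. Math. 178 (2005).

\bibitem{LP} G. Lambert and E. Paquette, The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices, Probab. Theory Related Fields 173 (2019).

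\bibitem{Lyt} E. Lytvynov, Fermion and boson random point processes as particle distributions of infinite free Fermi and Bose gases of finite density, Rev. Math. Phys. 14 (2002).

\bibitem{MM} E.S. Meckes and M.W. Meckes, Self-similarity in the circular unitary ensemble, arXiv:1507.05876.

\bibitem{Mo} M.Y. Mo, Universality in the two matrix model with a monomial quartic and a general even polynomial potential, Comm. Math. Phys. 291 (2009).

\bibitem{New} C.M. Newman, Normal fluctuations and the FKG inequalities, Comm. Math. Phys. 74 (1980).

\bibitem{NSW} M. Nikula, E. Saksman and C. Webb, Multiplicative chaos and the characteristic polynomial of the CUE: the $L^1$-phase, arXiv:1806.01831.

\bibitem{PZ} E. Paquette and O. Zeitouni, The extremal landscape for the C$\beta$E ensemble, arXiv:2209.06743.

\bibitem{RS} H. Reeh and S. Schlieder, Bemerkungen zur Unit\"ar\"aquivalenz von Lorentzinvarianten Feldern, Nuovo Cimento 22 (1961).

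\bibitem{Shch} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014).

\bibitem{Webb} C. Webb, The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the $L^2$-phase, Electron. J. Probab. 20 (2015).

\end{thebibliography}

\end{document}
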